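\documentclass[12pt,oneside]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amssymb}
\usepackage{mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}{Claim}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\bd{\partial X}
\def\vac{\mathbf{e}_\omega}
\def\av{\mathbf{a}}
\let\tens\otimes
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{$KK$-superrigid reduced group C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Let $\Gamma$ be a cocompact lattice in $\PSp(n,1)$, $n\geq2$, and let
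  $\Lambda$ be any ICC group with property (T). We prove that if
  $C^*_r\Gamma$ and $C^*_r\Lambda$ are $KK$-equivalent, then the factors
  $L\Gamma$ and $L\Lambda$ are isomorphic up to finite index and
  amplification. By a recent classification of finite index bimodules, the
  two groups are then commensurable. The main step is to show that every
  irreducible embedding of $L\Gamma$ into an amplification of itself has
  finite index.
\end{abstract}

\maketitle

\section{Introduction}

The reduced C*-algebra of a countable group $\Gamma$ records much of the
analysis on $\Gamma$: nuclearity detects amenability, and exactness detects
property A. Far less can be expected of its $KK$-equivalence class. For
instance, if $\Gamma$ has the Haagerup property, then $C^*_r\Gamma$ satisfies
the universal coefficient theorem \cite{HK,Tu}, and its class is determined by
its two $K$-groups. The first indication that more can survive was the
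following.

\begin{thm}[Skandalis \cite{Sk}]\label{thm:sk}
  If $\Gamma$ is a lattice in $\Sp(n,1)$, $n\geq2$, then $C^*_r\Gamma$ is not
  $K$-nuclear. In particular, it is not $KK$-equivalent to a nuclear
  C*-algebra.
\end{thm}

This extends to infinite hyperbolic groups with property (T) \cite{HG}.
Exactness has a $K$-theoretic counterpart too, and \v Spakula \cite{Sp} showed
that it fails for the uniform Roe algebras of certain expanders. The two
arguments have the same shape. A spectral gap produces a projection in a
tensor product, and the class of this projection is detected by a rank.

Such results say what an algebra cannot be equivalent to. They leave open how
much of the underlying group its class retains. In this paper we show that for
the cocompact lattices among Skandalis' examples it retains almost everything.
We write $L\Gamma$ for the group von Neumann algebra, and we call a bimodule
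\emph{bifinite} if it has finite dimension on both sides.

\begin{thm}\label{thm:main}
  Let $\Gamma$ be a cocompact lattice in $\PSp(n,1)$, $n\geq2$, and let
  $\Lambda$ be a countable ICC group with property (T). If $C^*_r\Gamma$ and
  $C^*_r\Lambda$ are $KK$-equivalent, then there is a nonzero bifinite
  $L\Gamma$--$L\Lambda$ bimodule.
\end{thm}

The equivalence is not assumed to respect units, order or traces. Some
hypothesis on $\Lambda$ is necessary, since $\Gamma\times H$ gives the same
class as $\Gamma$ whenever $C^*_rH$ is $KK$-equivalent to $\C$.

A spectral gap argument shows that each of the two factors embeds into an
amplification of the other. The difficulty is to exclude embeddings of
infinite index, and most of the paper is spent on this.

\begin{thm}\label{thm:index}
  Let $\Gamma$ and $\Lambda$ be cocompact lattices in $\PSp(n,1)$, $n\geq2$.
  Every $L\Gamma$--$L\Lambda$ bimodule of finite right dimension is a direct
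  sum of bifinite ones. In particular, for every $t>0$, every irreducible
  embedding $L\Gamma\subset(L\Lambda)^t$ has finite index.
\end{thm}

Bifinite bimodules were classified in the recent preprint \cite{OAI}. Its
theorem covers these lattices $\Gamma$ and an arbitrary countable ICC group
$\Lambda$. It says that every bifinite $L\Gamma$--$L\Lambda$ bimodule is a
summand of a finite sum of bimodules built from isomorphisms between finite
index subgroups and from finite dimensional representations. We use it only to
deduce the following.

\begin{cor}\label{cor:comm}
  In the situation of Theorem \ref{thm:main}, $\Gamma$ and $\Lambda$ have
  isomorphic subgroups of finite index. The same holds for two cocompact
  lattices in $\PSp(n,1)$, $n\geq2$, as soon as $L\Gamma$ embeds into an
  amplification of $L\Lambda$.
\end{cor}

Embeddings have been classified before for certain wreath products \cite{PV}
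and wreath-like products \cite{CIOS}, by methods which use an infinite abelian
normal subgroup. For the present lattices, the closest earlier results are
\cite{OAI}, where finite index is a hypothesis, and the theorem of Cowling and
Haagerup \cite{CH} that the weak amenability constant is $2n-1$. The latter
excludes embeddings which decrease $n$. Our proof of Theorem \ref{thm:index}
analyses the case of equality in their argument. Optimality of an approximate
identity was exploited, for another purpose, by Ozawa \cite{Oz}.

\smallskip

The next section fixes notation and collects standard facts. Theorem
\ref{thm:index} is proved in Section \ref{sec:index}. In the last section we
pass from $KK$-theory to embeddings, and obtain Theorem \ref{thm:main} and
Corollary \ref{cor:comm}.

\section{Definitions}

\subsection{Bimodules and multipliers}
A nontrivial group is ICC if its nontrivial conjugacy classes are infinite.
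Then $L\Gamma$ is a $\mathrm{II}_1$ factor, with trace $\tau$. The regular
representations are $\lambda$ and $\rho$, with $(\rho(a)\psi)(g)=\psi(ga)$. An
$M_1$--$M_2$ bimodule is a Hilbert space with commuting normal left and right
actions. Those of right dimension $t<\infty$ correspond to unital embeddings
of $M_1$ into the amplification $M_2^t$.

For a kernel $K$ on a set $S$ and an operator $T$ on $\ell^2S\tens\mathscr K$,
we write $K\circ T$ for the entrywise product, and $\|K\|$ for the completely
bounded norm of $T\mapsto K\circ T$. If $K(x,y)=\ip{a(y),b(x)}$, then
$\|K\|\leq\sup\|a\|\sup\|b\|$. Positive definite kernels preserve positivity.
A group is \emph{weakly amenable} if there are finitely supported functions
$u_i\to1$ such that the multipliers $\lambda(g)\mapsto u_i(g)\lambda(g)$ are
uniformly completely bounded.

\subsection{Quaternionic hyperbolic space}
Fix $n\geq2$ and put $G=\PSp(n,1)$, $Q=4n+2$ and $p=2n-2$. Let $X$ be the unit
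ball of $\HH^n$, with
$$
D(x,y)=|1-\ip{x,y}|^2,\qquad
\cosh^2d(x,y)=\frac{D(x,y)}{(1-|x|^2)(1-|y|^2)},
$$
where $\ip{x,y}=\sum\bar x_iy_i$. Let $o$ be the origin and $G_o$ its
stabilizer, and write $|g|=d(o,go)$. Balls of large radius $r$ have volume
comparable to $e^{Qr}$.

Fix a point $\infty\in\bd$. Let $N=\HH^{n-1}\times\im\HH$, with the product
$$(v,z)(v',z')=(v+v',z+z'+2\im\ip{v,v'}).$$
The Cayley transform identifies $\overline X\setminus\{\infty\}$ with
$N\times[0,\infty)$, and $o$ with $(1_N,1)$. We call the last coordinate $s_y$
of $y$ its \emph{height}. For $y=(\nu,s)$ and $y'=(\nu',s')$, write
$\nu^{-1}\nu'=(v,z)$ and
$$
q=q(y,y')=s+s'+|v|^2+z\in\HH .
$$
Then
\begin{equation}\label{eq:cayley}
  \cosh d(y,y')=\frac{|q|}{2\sqrt{ss'}},\qquad
  |q|^2=\mathrm{const}\cdot\frac{D(y,y')}{D(\infty,y)D(\infty,y')},
\end{equation}
and the volume element is a multiple of $s^{-Q/2-1}d\nu\,ds$. For $\xi\in\bd$
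put $dm_\xi(\eta)=D(\xi,\eta)^{-Q/2}d\eta$, where $d\eta$ is the round
measure. Then $m_\infty$ is a Haar measure on $N$.

The stabilizer of $\infty$ is generated by the left translations of $N$, the
dilations $(v,z,s)\mapsto(av,a^2z,a^2s)$, and a compact group of automorphisms
preserving $|v|$ and $|z|$. A \emph{horizontal field} is a left invariant
vector field on $N$ which is tangent to $\HH^{n-1}$ at the identity. These
fields generate the Lie algebra. We fix an orthonormal basis
$Y_1,\dots,Y_{2p}$ of them.

For $0\neq\omega\in\im\HH=\R^3$, the function
$\vac(v,z)=e^{-|\omega||v|^2+i\omega\cdot z}$ is the vacuum coefficient of a
Fock representation $\pi_\omega$ of $N$, which factors through a Heisenberg
group of dimension $2p+1$. We use three standard facts about these
representations (see \cite[Chapter 1]{Fo} and \cite{CH}).
\begin{itemize}
\item[(F1)] The functions $L_j(2|\omega||v|^2)\vac$ are positive definite,
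  where the Laguerre polynomials are given by
  $\sum_jr^jL_j(u)=(1-r)^{-p}e^{-ur/(1-r)}$.
\item[(F2)] The kernel $(2|\omega|/\pi)^p\vac(\nu^{-1}\nu')$ is idempotent
  under composition with respect to $dv$.
\item[(F3)] Right convolution with the distribution
  $\mathscr W=\pi^{-p}(-\Delta_z)^{n-1}\delta_0(z)\,dv$ is a self-adjoint
  unitary on $L^2(N)$. Indeed, $\pi_\omega(\mathscr W)$ is the parity
  operator.
\end{itemize}

\subsection{Lattices}
Lattices in $G$ are ICC, have property (T), and are weakly amenable \cite{CH}.
Given a cocompact lattice $\Gamma$, choose a real $b\in C_c^\infty(X)$ with
$\sum_\gamma b(\gamma x)^2=1$. The \emph{radialization} of a function $u$ on
$\Gamma$ is
$$
\bar u(x,x')=\int_{\Gamma\backslash G}\sum_{\gamma,\gamma'}
b(\gamma^{-1}gx)^2\,b(\gamma'^{-1}gx')^2\,u(\gamma^{-1}\gamma')\,dg,
$$
where $dg$ has mass one. This kernel is smooth and $G$-invariant, so it
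depends only on $d=d(x,x')$. Its value is the average of $u$ over a
probability measure whose atoms are $O(e^{-Qd})$.

We also need, for $\kappa>Q/2$, the estimate
\begin{equation}\label{eq:conv}
  \sum_{a\in\Gamma,\ |a|\leq L}e^{-\kappa|a^{-1}g|}
  \leq C_\kappa e^{\kappa L}e^{-\kappa|g|}.
\end{equation}
To see it, note that there are $O(e^{Q(i-j)})$ elements $a$ whose length is
within $1$ of $i$ and whose Gromov product with $g$ is within $1$ of $j$. For
these, $|a^{-1}g|=|g|+i-2j+O(1)$. Now sum over $0\leq j\leq i\leq L$.

\section{Proof of Theorem \ref{thm:index}}\label{sec:index}

It suffices to show that a nonzero bimodule $\mathscr Z$ of finite right
dimension has a nonzero sub-bimodule of finite left dimension. \emph{Suppose
that it has none.} Write $\mathscr Z=\theta(1)(\ell^2\Lambda\tens\C^k)$, where
$\theta:L\Gamma\to L\Lambda\tens M_k$ is a normal *-homomorphism, and scale
the trace so that $\theta(1)$ has trace $1$. Each $\theta(\gamma)$ is then a
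unit vector in $L^2(L\Lambda\tens M_k)=\ell^2\Lambda\tens\C^k\tens\C^k$. Let
$\mu_\gamma(g)$ be the squared norm of its component at $g\in\Lambda$.

\begin{claim}\label{cl:thin}
  There is $\delta<Q$ such that
  $\sum_{\gamma\in\Gamma}\sum_{|g|\leq r}\mu_\gamma(g)=O(e^{\delta r})$.
\end{claim}
For subgroups this is Corlette's gap theorem \cite{Cor}. We fix $\ell>1$ with
$\delta\ell<Q$. The claim then says that $\theta$ stretches most elements of
$\Gamma$ by a factor of at least $\ell$. We shall show that this is
impossible.

For $t>0$, let $\varphi_t=(\cosh d)^{-2t}$ and $c_t=4^t/(4\pi\Gamma(2t))$,
where $\Gamma(\cdot)$ is Euler's function. Note that $c_t$ is comparable to
$t$ for small $t$. Define kernels on $X$ by
\begin{align*}
  k_\alpha&=\int_{\R^3}e^{-|\omega|\re q+i\omega\cdot z}
  |\omega|^{\alpha-3}d\omega\quad(\alpha>0),\qquad
  K_t^+=c_t(ss')^tk_{2t},\\
  K_t^-&=c_t(ss')^t\int_{\R^3}\Bigl(1-\frac{2|\omega||v|^2}p\Bigr)
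  e^{-|\omega|\re q+i\omega\cdot z}|\omega|^{2t-3}d\omega .
\end{align*}
By (F1), both $K_t^\pm$ are positive definite. They equal $1$ on the diagonal.
We view kernels on $X$ as kernels on $\Lambda$ through the orbit of $o$.

\begin{claim}\label{cl:upper}
  $\|\varphi_t-nK_t^++(n-1)K_t^-\|\to0$ as $t\to0$.
\end{claim}

\begin{claim}\label{cl:lower}
  Let $\mathscr K=\C^k\tens\ell^2\Gamma$. For $R\in\N$ there are a unit vector
  $\Psi_R\in\ell^2\Lambda\tens\C^k\tens\mathscr K$ and a self-adjoint
  contraction $W_R$ on $\ell^2\Lambda\tens\mathscr K$ such that:
  \begin{itemize}
  \item[(i)] $W_R$ commutes with $\lambda(\Lambda)$;
  \item[(ii)] $\Psi_R$ is finitely supported in $\Lambda$ and lies in
    $\mathscr H_R\tens\mathscr K$, for a subspace
    $\mathscr H_R\subset\ell^2\Lambda\tens\C^k$ of dimension $O(e^{QR})$;
  \item[(iii)] there is $C$ such that for all $c>0$,
    $$\liminf_{R\to\infty}\ip{(\varphi_{c/R}\circ W_R)\Psi_R,\Psi_R}
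    \geq2n-1-Ce^{-4c\ell}.$$
  \end{itemize}
\end{claim}
These are versions of the upper and the lower bound of Cowling and Haagerup.
They nearly agree, so $W_R$ must act almost as $+1$ on the functions making up
$K_t^+$, and almost as $-1$ on those making up $K_t^-$. To use this, we cut
each element of $\Lambda$ into a product $gw$, and look at both pieces from
the point where the cut is made.

Let $Z=\{(\xi,y)\in\bd\times\overline X\mid\xi\neq y\}$, and let
$\varrho(\xi,y)$ be the distance from $o$ to the geodesic joining $y$ to
$\xi$. A \emph{test function} is a continuous $H:Z\to\C$ with
$H=O(e^{-Q\varrho})$. Let $\chi$ be a linear combination of decaying
exponentials and indicators of bounded intervals in $[0,\infty)$. We put
$$
\Phi_R(H,\chi)=R^{-1/2}\sum_{g,w\in\Lambda}
H(g^{-1}\infty,wo)\,\chi(|w|/R)\;\delta_g\tens\delta_w\tens\Psi_R(gw).
$$
We let $W_R$ act on the $w$ and $\mathscr K$ factors. Operators on
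$\ell^2\Lambda\tens\C^k$ will act on the $g$ and $\C^k$ factors, so they
commute with $W_R$.

Given $y\in X$, there are $O((1+j)e^{Qj})$ points $go$ which lie within $j$ of
the ray $[y,\infty)$ and have $d(go,y)$ in a prescribed unit interval. Hence
\begin{equation}\label{eq:count}
  \limsup_R\|\Phi_R(H,\chi)\|^2\leq C\|\chi\|_2^2
  \sum_{j\geq0}(1+j)e^{Qj}\sup_{j\leq\varrho\leq j+1}|H|^2<\infty.
\end{equation}
Limits in $R$ are now taken along a fixed free ultrafilter. In the ultraproduct
we obtain vectors $\Phi(H,\chi)$ and a self-adjoint operator $W$. Write
$\Phi(H)=\Phi(H,1_{[0,\ell]})$. By the Riesz representation theorem and the
tail estimate in \eqref{eq:count}, there is a Radon measure $m$ on $Z$ with
$$\ip{\Phi(H),\Phi(H')}=\int H\overline{H'}\,dm$$
for all test functions. It is carried by the pairs $(\xi,\eta)$ of boundary
points, because each fixed $w$ contributes $O(1/R)$.

For $x\in X$, put $U_x(y)=s_x^Qk_Q(x,y)$ and $U=U_o$. Since
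$k_2=4\pi|q|^{-2}$,
\begin{equation}\label{eq:U}
  U_x(y)=4\pi s_x^Q\,\partial_{s_x}^{Q-2}|q(x,y)|^{-2}.
\end{equation}
As $|q(o,y)|$ is comparable to $e^{2\varrho(\infty,y)}$, the function $U$ and
its horizontal derivatives are $O(e^{-2Q\varrho(\infty,\cdot)})$. Also
$U\circ h^{-1}=U_{ho}$ if $h\infty=\infty$.

\begin{claim}\label{cl:sign}
  Let $\xi\mapsto h_\xi\in G$ be continuous on an open subset of $\bd$, with
  $h_\xi\infty=\xi$. Let $\beta$ be a continuous function with compact support
  in this subset, and $Y$ a horizontal field. The test functions
  $$H_+(\xi,y)=\beta(\xi)U(h_\xi^{-1}y),\qquad
  H_-(\xi,y)=\beta(\xi)(YU)(h_\xi^{-1}y)$$
  satisfy $W\Phi(H_\pm)=\pm\Phi(H_\pm)$.
\end{claim}

\begin{claim}\label{cl:rigid}
  We have $dm(\xi,\eta)=dm_\xi(\eta)\,dm_0(\xi)$ for a finite measure $m_0$.
  For every bounded sequence $T=(T_R)$ of operators on
  $\ell^2\Lambda\tens\C^k$, there is $E_T\in L^\infty(\bd,m_0)$ such that
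  $$\ip{T\Phi(H),\Phi(H')}=\int E_T(\xi)\,H\overline{H'}\,dm$$
  for all test functions $H,H'$.
\end{claim}
This is the central step. It says that the continuation $w$ is uniformly
distributed whatever is measured on $g$, and that different backward
directions $\xi$ do not interfere. One then expects $\dim\mathscr H_R$ to be
at least about $e^{Q\ell R}$, contrary to Claim \ref{cl:lower}(ii). The next
claim supplies a substitute for entropy which makes this precise. For
$j\in\Z^{4n}$, let $M_j$ be multiplication by
$g\mapsto\exp(i\,j\cdot g^{-1}\infty)$, where $\bd\subset\R^{4n}$. Write
$T^a=\rho(a)T\rho(a)^*$.

\begin{claim}\label{cl:lyap}
  Let $Q/2<\kappa<Q$. There are Hermitian forms $f_R$ on the finitely
  supported vectors of $\ell^2\Lambda\tens\C^k$, and a constant $C$ independent
  of $R$, such that:
  \begin{itemize}
  \item[(i)] $f_R\geq-QR/2-C$ and $\ip{f_R\Psi_R,\Psi_R}\leq0$;
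  \item[(ii)] $\|f_R^a-f_R\|\leq C|a|$ and $\|[f_R,M_j]\|\leq C|j|$;
  \item[(iii)] if $P$ is a probability measure on $\{|a|\leq L\}$ whose atoms
    are at most $Be^{-QL}$, then
    $\sum_aP(a)f_R^a-f_R\geq(Q-\kappa)L-\log B-C$.
  \end{itemize}
\end{claim}

\begin{claim}\label{cl:end}
  $\ell\leq1$.
\end{claim}
This contradiction proves the theorem. We now prove the claims in turn.

\begin{proof}[Proof of Claim \ref{cl:thin}]
  Let $\mathscr Q$ be the commutant of $\theta(L\Gamma)$ on $\mathscr Z$, with
  the trace $\Tr$ that measures left dimension. The columns
  $\zeta_1,\dots,\zeta_k\in\mathscr Z$ of $\theta(1)$ are bounded vectors for
  $L\Gamma$. So
  $A=\sum_{i,\gamma}\ip{\,\cdot\,,\theta(\gamma)\zeta_i}\theta(\gamma)\zeta_i$
  is a positive element of $\mathscr Q$, and
  $\Tr(AT)=\sum_i\ip{T\zeta_i,\zeta_i}$ for $T\in\mathscr Q$. It follows that
  $A\in L^2(\mathscr Q)$, and that $u(g)=\sum_\gamma\mu_\gamma(g)$ is a
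  constant multiple of $\Tr(AA^g)$.

  The representation $\Ad\rho$ on $L^2(\mathscr Q)$ has no nonzero invariant
  vector. Indeed, a spectral projection of its absolute value would cut out a
  sub-bimodule of finite left dimension. Thus $\bar u$ is a $G_o$-biinvariant
  coefficient of the induced representation of $G$, which has no invariant
  vectors either. As $G$ has property (T), such coefficients are
  $O(e^{-\alpha d})$ for some $0<\alpha<Q$ \cite{Cow}. Since $u\geq0$,
  \[
  \sum_{|g|\leq r}u(g)\leq C\int_{d(o,x)\leq r+C}\bar u(o,x)\,dx
  =O(e^{(Q-\alpha)r}).\qedhere
  \]
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:upper}]
  For $\re a>0$, let $\Theta_a$ be the kernel obtained from $K_t^+$ by
  replacing $\re q$ with $a\re q$. With $r=(a-1)/(a+1)$, the generating
  function in (F1) gives
  $$
  e^{-a|\omega||v|^2+i\omega\cdot z}
  =(1-r)^p\sum_jr^jL_j(2|\omega||v|^2)\vac .
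  $$
  The associated kernel has norm at most $(|1-r|/(1-|r|))^p$. Integrating in
  $\omega$ and using the Cauchy--Schwarz inequality, we get
  $$\|\Theta_a\|\leq\Bigl(\frac{|a|+1}{\re a}\Bigr)^p(\re a)^{-2t}.$$
  By Cauchy's estimates, $\Xi_a=-\partial_a(\Theta_a/a)$ is bounded and
  Lipschitz in $a\in[1,\infty)$, uniformly for $t\leq1/4$.

  For $t>1$, Riesz's formula for the Laplace transform over the light cone in
  $\R^4$ \cite{Ri} reads
  $$\varphi_t=\frac{2\Gamma(t+1/2)}{\Gamma(t-1)\Gamma(3/2)}
  \int_1^\infty\Theta_a\,(a^2-1)^{t-2}da.$$
  (The constant can be checked on the diagonal, where $\Theta_a=a^{-2t}$.)
  Integration by parts gives
  $$\varphi_t=\frac{\Gamma(t+1/2)}{\Gamma(t)\Gamma(3/2)}
  \int_1^\infty\Xi_a\,(a^2-1)^{t-1}da,$$
  and this holds for all $t>0$ by analytic continuation. As $t\to0$, the
  measure against which $\Xi_a$ is integrated has mass tending to $1$ and
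  concentrates at $a=1$. Hence $\|\varphi_t-\Xi_1\|\to0$.

  The kernel $\Xi_1$ is obtained by inserting the factor
  $1+|\omega||v|^2+|\omega|(s+s')$ into the integral for $K_t^+$. The first
  two terms give $nK_t^+-(n-1)K_t^-$. The last has norm $O(\sqrt t)$, again by
  the Cauchy--Schwarz inequality in $\omega$.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:lower}]
  Fix a real unit vector $\zeta\in C_c^\infty(N)\subset L^2(N)$, and let
  $\zeta_R$ be its normalized dilate by $e^R$. The points $(\nu,1)$, for $\nu$
  in the support of $\zeta_R$, lie within $R+O(1)$ of $(1_N,e^{2R})$. Move
  this center to $o$ by an element of $G$, and call the resulting points
  $x_\nu$. Let $\mathscr F$ be a bounded fundamental domain for
  $\Gamma\backslash G$, and put
  $$\zeta_\gamma(g,\nu)=\zeta_R(\nu)\,b(\gamma^{-1}gx_\nu)^2
  \in L^2(\mathscr F\times N),\qquad\beta_\gamma=\ip{\zeta_\gamma,\zeta_R}.$$
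  Then $\beta$ is a probability measure on $\{|\gamma|\leq R+O(1)\}$. By
  convexity,
  $\|\sum a_\gamma\zeta_\gamma\|^2\leq\sum|a_\gamma|^2\beta_\gamma$. So by
  (F3) the matrix
  $A_{\gamma\gamma'}=\ip{\mathscr W\zeta_{\gamma'},\zeta_\gamma}
  (\beta_\gamma\beta_{\gamma'})^{-1/2}$, indexed by the support of $\beta$, is
  a self-adjoint contraction. Define
  $$
  \Psi_R=\sum_\gamma\beta_\gamma^{1/2}\theta(\gamma)\tens\delta_\gamma,\qquad
  W_R(x\tens\delta_{\gamma'})=\sum_\gamma A_{\gamma\gamma'}\,
  x\,\theta(\gamma'^{-1}\gamma)\tens\delta_\gamma .
  $$
  The operator $W_R$ is a conjugate of $1\tens A$ by a partial isometry, and
  it commutes with left multiplication by $L\Lambda\tens M_k$. This gives (i).

  Put $u(\gamma)=\sum_g\mu_\gamma(g)\varphi_t(o,go)$, with $t=c/R$. Taking the
  entrywise product of $\varphi_t$ with a right convolution operator
  multiplies its $g$-th coefficient by $\varphi_t(o,go)$. Therefore
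  $$
  \ip{(\varphi_t\circ W_R)\Psi_R,\Psi_R}
  =\sum_{\gamma,\gamma'}\ip{\mathscr W\zeta_{\gamma'},\zeta_\gamma}
  u(\gamma^{-1}\gamma')=\mathscr W\bigl(\psi_R\cdot F(|q|^2)\bigr).
  $$
  Here $q=2+|v|^2+z$, the smooth function $F:[4,\infty)\to[0,1]$ is defined by
  $\bar u=F(4\cosh^2d)$, and $\psi_R(v,z)=\psi(e^{-R}v,e^{-2R}z)$ with
  $\psi(\nu)=\int\zeta(\nu')\zeta(\nu'\nu)\,d\nu'$.

  We evaluate this using $\Delta_z^{n-1}|z|^{2n-2}=(2n-1)!$, polar coordinates
  in $v$, and the variable $r=(2+|v|^2)^2$. The result is
  $$
  \frac{(-1)^{n-1}(2n-1)}{(n-2)!}\sum_{i=0}^{n-1}e^{-4iR}\int_4^\infty
  F^{(n-1-i)}(r)\,B(r)\,\chi_i\bigl(e^{-2R}(\sqrt r-2)\bigr)\,dr .
  $$
  Here $B(r)=(\sqrt r-2)^{2n-3}r^{-1/2}$, and the $\chi_i$ are fixed smooth
  compactly supported functions on $[0,\infty)$, with $\chi_0(0)=1$. They are
  spherical averages of $z$-derivatives of $\psi$ of order $2i$.

  Since $B$ vanishes at $4$ to order $2n-3\geq n-1$, we can integrate by parts
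  without boundary terms. We have $B^{(j)}=O(r^{n-2-j})$ for all $j$, and
  moreover $B^{(n-1)}=O(r^{-3/2})$ and $\int_4^\infty B^{(n-1)}=(n-2)!$. The
  expression thus becomes
  \begin{equation}\label{eq:CH}
    \frac{2n-1}{(n-2)!}\int_4^\infty FB^{(n-1)}dr
    +O\Bigl(e^{-2R}\int_4^{Ce^{4R}}F(r)\frac{dr}{\sqrt r}\Bigr)+o(1),
  \end{equation}
  with constants independent of $c$.

  As $R\to\infty$, $u\to1$ pointwise, so the first term of \eqref{eq:CH} tends
  to $2n-1$. The measure in the second term has bounded mass, and only $o(1)$
  of it lies in $r\leq e^{4R-\sqrt R}$. For the remaining $r$ we have
  $d=2R+o(R)$. Splitting the sum defining $u$ at $|g|=2\ell R$, and using Claim
  \ref{cl:thin}, we obtain
  $$F(r)\leq Ce^{-Qd}e^{2\delta\ell R}+(\cosh2\ell R)^{-2c/R}
  =e^{-4c\ell}+o(1).$$
  This proves (iii).

  Finally, truncate $\Psi_R$ to a finite subset of $\Lambda$, with an error
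  tending to $0$, and renormalize. Claim \ref{cl:upper} shows that (iii) is
  unaffected. Let $\mathscr H_R$ be the span of the truncated columns of the
  $\theta(\gamma)$ with $\beta_\gamma\neq0$. Then (ii) holds.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:sign}]
  Fix $c\geq1$ and put $t=c/R$. Constants $C$ will not depend on $c$ or on
  large $R$. The operators $K_t^\pm\circ(1\mp W_R)$ are positive, so Claims
  \ref{cl:upper} and \ref{cl:lower} give
  \begin{equation}\label{eq:defect}
    \lim_R\ip{(K_t^\pm\circ(1\mp W_R))\Psi_R,\Psi_R}\leq Ce^{-4c\ell}.
  \end{equation}

  Let $\av^\alpha(y)$, for $y=(\nu,s)$, be the field of vectors
  $\omega\mapsto|\omega|^\alpha e^{-|\omega|s}\pi_\omega(\nu)1$, where $1$ is
  the vacuum. We take inner products of fields with respect to
  $|\omega|^{-3}d\omega$, so that
  $\ip{\av^\alpha(y'),\av^{\alpha'}(y)}=k_{\alpha+\alpha'}(y,y')$. Applying
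  $\sum_jY_j\tens Y_j$ to the kernel $\vac(\nu^{-1}\nu')$ multiplies it by
  $4|\omega|(p-2|\omega||v|^2)$. Hence $K_t^+$ and $K_t^-$ are the Gram
  kernels of the vectors
  \begin{equation}\label{eq:features}
    c_t^{1/2}s_y^t\,\av^t(y)\qquad\text{and}\qquad
    (c_t/4p)^{1/2}s_y^t\bigl(Y_j\av^{t-1/2}(y)\bigr)_j .
  \end{equation}

  For $g\in\Lambda$ with $\beta(g^{-1}\infty)\neq0$, the element
  $gh_{g^{-1}\infty}$ fixes $\infty$. It sends $o$ to a point $x_g$ at bounded
  distance from $go$. The function $y\mapsto H_+(g^{-1}\infty,g^{-1}y)$ is a
  bounded multiple of $U_{x_g}$. The corresponding function for $H_-$ is a
  bounded combination of the $s_{x_g}^{1/2}Y_jU_{x_g}$. Put
  $$F_g^\pm(y)=(s_y/s_{x_g})^tH_\pm(g^{-1}\infty,g^{-1}y).$$
  We have
  \begin{align*}
    (s_y/s_x)^tU_x(y)&=\ip{s_y^t\av^t(y),s_x^{Q-t}\av^{Q-t}(x)},\\
    (s_y/s_x)^ts_x^{1/2}Y_jU_x(y)
    &=\ip{s_y^tY_j\av^{t-1/2}(y),s_x^{Q-t+1/2}\av^{Q-t+1/2}(x)}.
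  \end{align*}
  Polar coordinates give
  $k_\alpha=4\pi\Gamma(\alpha-1)|q|^{-\alpha}\sin((\alpha-1)\phi)/\sin\phi$
  for $\alpha>1$, where $\cos\phi=\re q/|q|$. So for $|\alpha-Q|\leq1$, the Gram
  matrix of the vectors $s_{x_g}^\alpha\av^\alpha(x_g)$ has entries
  $O(e^{-2\alpha|g^{-1}g'|})$. It is bounded, by the Schur test. Comparison
  with \eqref{eq:features} shows that
  $$Ct^{-1}K_t^\pm(y,y')-\sum_g\overline{F_g^\pm(y)}F_g^\pm(y')$$
  is positive definite. Since $(1\mp W_R)^2\leq2(1\mp W_R)$, we deduce from
  \eqref{eq:defect} that
  $$\lim_R\frac1R\sum_g\|(1\mp W_R)F_g^\pm\Psi_R\|^2\leq Ce^{-4c\ell}.$$

  For $y=gwo$ we have $\log(s_{x_g}/s_y)=2|w|+O(1+\varrho(g^{-1}\infty,wo))$.
  As $H_\pm=O(e^{-2Q\varrho})$ and $t\to0$, the count behind \eqref{eq:count}
  allows us to replace $(s_y/s_{x_g})^t$ by $e^{-2c|w|/R}$ in the limit. Since
  $W_R$ commutes with $\lambda(g)$, we conclude that
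  \begin{equation}\label{eq:laplace}
    \|(1\mp W)\Phi(H_\pm,e^{-2c\,\cdot})\|\leq Ce^{-2c\ell}\qquad(c\geq1).
  \end{equation}

  By \eqref{eq:count}, the inner product of $(1\mp W)\Phi(H_\pm,\chi)$ with a
  fixed vector has the form $\int\chi\psi$, for some $\psi\in L^2(0,\infty)$.
  The entire function $c\mapsto\int_0^\ell e^{2c(\ell-x)}\psi(x)\,dx$ has
  exponential type. It is bounded on the left half plane and, by
  \eqref{eq:laplace}, on the positive axis. The Phragm\'en--Lindel\"of
  principle makes it constant, and it tends to $0$ at $-\infty$. So $\psi=0$
  on $[0,\ell]$, and we may take $\chi=1_{[0,\ell]}$.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:rigid}]
  Regard $\Phi$ as an isometry defined on $L^2(m)$, and put
  $\tilde T=\Phi^*T\Phi$. Continuous functions of $wo$ commute with $T_R$, so
  $\tilde T$ commutes with multiplication by functions of $\eta$. Since $T$
  commutes with $W$, Claim \ref{cl:sign} gives
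  \begin{equation}\label{eq:orth}
    \ip{\tilde TH_+,H_-}=0,
  \end{equation}
  where the data defining $H_+$ and $H_-$ may be chosen independently. Below,
  $\xi\mapsto k_\xi\in G_o$ denotes a smooth map with $k_\xi\infty=\xi$. Such a
  map exists on the complement of any point of $\bd$.

  \emph{Step 1: the measure.} Let $\beta$ be as in Claim \ref{cl:sign}, and let
  $m'$ be the image of $|\beta(\xi)|^2m$ under
  $(\xi,\eta)\mapsto k_\xi^{-1}\eta\in N$. By \eqref{eq:count}, $m'$
  integrates $|q(o,\cdot)|^{-Q}$. Apply \eqref{eq:orth} with $T=1$ and
  $h_\xi=k_\xi h$, where $h$ is a translation composed with a dilation. This
  gives $\int Y(U_x^2)\,dm'=0$ for every $x\in X$ and every horizontal $Y$.
  For $\psi\in C_c^\infty(N)$, the functions
  \begin{equation}\label{eq:approx}
    \psi_s=s^{-Q/2}\int_N\psi(\nu)\,U_{(\nu,s)}^2\,d\nu
  \end{equation}
  on $N$ are convolutions of $\psi$ with dilates of
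  $U^2=O(|q(o,\cdot)|^{-2Q})$. As $s\to0$ they converge, together with their
  first left invariant derivatives, to a positive multiple of $\psi$. The
  convergence is uniform even with the weight $|q(o,\cdot)|^Q$. Hence $Ym'=0$
  for all horizontal $Y$, and $m'$ is a multiple of Haar measure. As $\beta$
  is arbitrary, $m$ has the asserted form.

  \emph{Step 2: a space of functions independent of $\xi$.} Let
  $\mathscr L_+^\xi$ and $\mathscr L_-^\xi$ be the closed spans in
  $L^2(m_\xi)$ of the functions $U\circ h^{-1}$ and $(YU)\circ h^{-1}$
  respectively, where $h\infty=\xi$. By Step 1, \eqref{eq:orth} extends to all
  $H_\pm\in L^2(m)$ with $H_\pm(\xi,\cdot)\in\mathscr L_\pm^\xi$.

  Let $\mathscr E\subset C^\infty(\bd)$ be the real span of the functions
  $1/D(x,\cdot)$, $x\in X$, and of their derivatives in $x$. This space is
  $G_o$-invariant. Write $D_\xi=D(\xi,\cdot)$ and $Y^\xi=(k_\xi)_*Y$. We assert
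  that if $u\in\mathscr E$ vanishes at $\xi$ to a sufficiently high order $l$,
  then
  \begin{equation}\label{eq:levels}
    D_\xi u\in\mathscr L_+^\xi,\qquad Y^\xi(D_\xi u)\in\mathscr L_-^\xi.
  \end{equation}

  We may assume that $\xi=\infty$. For large $l$, both $\psi=D_\infty u$ and
  $Y\psi$ lie in $L^1(N)\cap L^2(N)$. By \eqref{eq:cayley}, $\psi$ is a
  combination of $x$-derivatives of $k_2(x,\cdot)$. So its Fourier component in
  $z$ at each $\omega\neq0$ is fixed by the idempotent in (F2). Therefore
  $\int\psi(\nu)U_{(\nu,1)}d\nu=A\psi$, where $A$ is the Fourier multiplier in
  $z$ with symbol $\mathrm{const}\cdot|\omega|^{Q-3-p}e^{-|\omega|}$. Thus
  $A\psi\in\mathscr L_+^\infty$ and $AY\psi\in\mathscr L_-^\infty$. Both
  subspaces are invariant under translations in $z$, so they reduce $A$. Since
  $A$ is injective, \eqref{eq:levels} follows.

  \emph{Step 3: a differential equation.} Let $O\subset\bd$ be a small open
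  ball, and $\Omega$ the complement of a slightly larger one. Let
  $\chi\in C_c^\infty(O)$ be real, let $u\in\mathscr E$, and put
  $\varepsilon=\|(1-\chi)u\|_{C^{l+1}}$.

  For $\xi\in\Omega$ there is $u_\xi\in\mathscr E$ with the same $l$-jet at
  $\xi$ as $u$, and with $\|u_\xi\|_{C^{l+1}}=O(\varepsilon)$. Indeed, at one
  point we can choose a linear section of the jet map on its finite
  dimensional range, and then rotate it by $G_o$. The difference
  $(u-u_\xi)-\chi u$ vanishes to order $l$ at $\xi$, and its $C^{l+1}$ norm is
  $O(\varepsilon)$. Both $m_\xi$ and $Y^\xi$ have at most a power singularity
  at $\xi$. So if $l$ is large, \eqref{eq:levels} shows that $D_\xi\chi u$ and
  $Y^\xi(D_\xi\chi u)$ lie within $O(\varepsilon)$ of $\mathscr L_+^\xi$ and
  $\mathscr L_-^\xi$, uniformly in $\xi\in\Omega$.

  Fix $\beta,\beta'\in L^\infty(\Omega,m_0)$, and consider the distribution on
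  $O$ given by
  $$
  \mathscr D(\psi)=\bigl\langle\tilde T(\beta D_\xi1_O),\,
  \beta'D_\xi^{-1}Y^\xi(D_\xi^2\psi)\bigr\rangle .
  $$
  The function $\chi u$ depends only on $\eta$, so it commutes with
  $\tilde T$. Hence, by \eqref{eq:orth},
  \begin{equation}\label{eq:square}
    \mathscr D(\chi^2u^2)
    =2\ip{\tilde T(\beta D_\xi\chi u),\beta'Y^\xi(D_\xi\chi u)}
    =O\bigl(\varepsilon\|\chi u\|_{C^1}+\varepsilon^2\bigr).
  \end{equation}

  To choose $u$, we use horospherical coordinates whose point $\infty$ lies
  outside $\overline O$; this is allowed because $\mathscr E$ is
  $G_o$-invariant. By \eqref{eq:cayley} and \eqref{eq:U}, the function
  $u=U_{(\nu,s)}/D_\infty$ belongs to $\mathscr E$. If $\nu$ stays in a
  compact subset of the interior of $\{\chi=1\}$, then $\varepsilon=O(s^Q)$
  and $\|\chi u\|_{C^1}=O(s^{-1})$. Integrate \eqref{eq:square} as in
  \eqref{eq:approx} and let $s\to0$. Since $Q-1>Q/2$, we get
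  $\mathscr D(D_\infty^{-2}\psi)=0$. As $\chi$ and $\psi$ vary, this shows that
  $\mathscr D=0$.

  Consequently, for almost every $\xi\in\Omega$, the function
  $D_\xi^{-1}\tilde T(\beta D_\xi1_O)(\xi,\cdot)$ is killed on $O$ by all the
  fields $Y^\xi$. They generate the Lie algebra, so it is constant there. We
  obtain a bounded operator $S$ on $L^2(\Omega,m_0)$ such that
  $$\tilde T(\beta D_\xi1_O)=(S\beta)D_\xi\quad\text{on }\Omega\times O.$$
  The same argument for $T^*$ gives an operator $S'$.

  \emph{Step 4: comparison with the adjoint.} For $\eta\in O$, let $B_\eta$ be
  multiplication by $D(\cdot,\eta)^{2-Q/2}$ on $L^2(\Omega,m_0)$. For
  $\psi\in C_c(O)$, we compute $\ip{\tilde T(\beta D_\xi\psi),\beta'D_\xi1_O}$
  in two ways, and find
  $$\int_O\psi(\eta)\ip{B_\eta S\beta,\beta'}\,d\eta
  =\int_O\psi(\eta)\ip{B_\eta\beta,S'\beta'}\,d\eta.$$
  Thus $B_\eta SB_\eta^{-1}=S'^*$ for all $\eta\in O$, and $S$ commutes with
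  every $B_{\eta'}^{-1}B_\eta$.

  These functions separate the points of $\Omega$. Indeed $2-Q/2\neq0$, and if
  $D_\xi$ and $D_{\xi'}$ are proportional on $O$, then they are proportional
  everywhere by analyticity, so $\xi=\xi'$. Hence $S$ is a multiplication
  operator. The compression of $\tilde T$ to $\Omega\times O$ is therefore
  multiplication by a function of $\xi$.

  Since $\tilde T$ commutes with functions of $\eta$, and the balls can be taken
  arbitrarily small, $\tilde T$ is itself a multiplication operator. Its symbol
  is locally independent of $\eta$, and $\bd\setminus\{\xi\}$ is connected.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:lyap}]
  On Hilbert--Schmidt operators, consider the positive maps
  $$\mathscr G(T)=\sum_{a\in\Lambda}e^{-\kappa|a|}T^a,\qquad
  \mathscr P(T)=\sum_{|j|=1}M_jTM_j^*.$$
  The representation $\Ad\rho$ on these operators is a multiple of the regular
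  one. The Schur test and \eqref{eq:conv} show that
  $\|\sum_{|a|\leq L}\lambda(a)\|=O(e^{\kappa'L})$ for each $\kappa'>Q/2$.
  Hence $\mathscr G$ is bounded.

  Let $\Pi$ be the projection onto $\mathscr H_R+\delta_1\tens\C^k$. For a
  small $\varepsilon>0$ independent of $R$, put
  $$h=\sum_{i\geq0}\varepsilon^i(\mathscr G\mathscr P)^i\mathscr G(\Pi),
  \qquad\text{so that}\qquad h=\mathscr G(\Pi+\varepsilon\mathscr Ph).$$
  Then $\|h\|\leq\|h\|_2=O(e^{QR/2})$. The second formula shows that
  $$h\geq\Pi,\qquad h\geq e^{-\kappa|\cdot|},\qquad
  h\geq e^{-\kappa|a|}h^a,\qquad h\geq\varepsilon M_jhM_j^*\quad(|j|=1).$$
  For $P$ as in (iii), it also gives
  $\sum_aP(a)h^a\leq C_\kappa Be^{-(Q-\kappa)L}h$, by \eqref{eq:conv}.

  Define $f_R=\lim_{r\downarrow0}-\log(h+r)$. This form is finite on finitely
  supported vectors, since it is at most $\kappa|\cdot|$. Operator monotonicity
  of the logarithm gives (i) and (ii). Together with operator concavity it
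  gives (iii).
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:end}]
  We follow the mean value of $f=f_R$ as the cut moves along the geodesic. Write
  $H\Psi^w$ for the vector $g\mapsto H(g^{-1}\infty,wo)\Psi_R(gw)$. If $H$ has
  compact support, then $\sum\|H\Psi^w\|^2=O(1)$, where the sum is over the
  $w$ whose length lies in any given unit interval.

  We first show that a smooth splitting does not change the mean value in the
  limit. Let $H$ be real and compactly supported. Let $\beta_i$ be finitely
  many real functions on $Z$, smooth in $\xi$ with jointly continuous
  derivatives, such that $\sum\beta_i^2=1$ on the support of $H$. We may assume
  that they have compact support. The error made by splitting is the real
  number
  $$
  \Delta_w=\ip{fH\Psi^w,H\Psi^w}-\sum_i\ip{f\beta_iH\Psi^w,\beta_iH\Psi^w}
  =\sum_i\ip{[f,\beta_i]\beta_iH\Psi^w,H\Psi^w}.
  $$
  Extend $\beta_i$ in the variable $\xi$ to the torus $\R^{4n}/2\pi\Z^{4n}$.
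  This gives $\beta_i=\sum_j\beta_{ij}(y)M_j$, with
  $\sum_j(1+|j|)\|\beta_{ij}\|_\infty<\infty$. So
  $\Delta_w=O(\|H\Psi^w\|^2)$, by Claim \ref{cl:lyap}(ii).

  Apply Claim \ref{cl:rigid} to the sequences $[f_R,M_j]$. It shows that the
  limit of $R^{-1}\sum_{|w|\leq\ell R}\Delta_w$ is unchanged if, in the last
  expression for $\Delta_w$, the factor $\beta_i$ outside the commutator is
  moved to the second argument. As $[f,\beta_i]$ is skew-adjoint, this move
  replaces $\Delta_w$ by $-\overline{\Delta_w}$. Therefore
  \begin{equation}\label{eq:split}
    \lim_R\frac1R\sum_{|w|\leq\ell R}\Delta_w=0.
  \end{equation}

  For $y\in X$ and $\sigma\in\R$, put $d=d(o,y)$. Let $x_\sigma(\xi,y)$ be the
  point at signed distance $d+\sigma$ from $y$ in the direction of $\xi$. In
  homogeneous coordinates it is
  $$(y,1)\,e^{-d-\sigma}\cosh d
  +(\xi,1)(1-\ip{y,\xi})^{-1}\frac{\sinh(d+\sigma)}{\cosh d}.$$
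  Thus $x_\sigma$ and its $\xi$-derivatives extend continuously to $Z\times\R$.
  Let $b$ be the partition function for $\Lambda$, fix a large $L$, and put
  $$H^\sigma=b(x_\sigma),\qquad
  H_a^\sigma=b(x_{\sigma+L})\,b(a^{-1}x_\sigma)\quad(a\in\Lambda).$$
  These functions have compact support, locally uniformly in $\sigma$. For
  $r\geq0$ define
  $$J(r)=\sum_w\ip{fH^{r-|w|}\Psi^w,H^{r-|w|}\Psi^w}.$$
  Only those $w$ with $|w|=r+O(1)$ contribute. The point
  $gx_{r-|w|}(g^{-1}\infty,wo)$ lies at distance $r$ from $gwo$ on the ray to
  $\infty$, so it depends only on $gw$ and $r$. Hence
  \begin{equation}\label{eq:mass}
    \sum_w\|H^{r-|w|}\Psi^w\|^2=1.
  \end{equation}
  By Claim \ref{cl:lyap}, $J(r)\geq-QR/2-C$, and
  $J(0)=\sum_wb(wo)^2\ip{f^{w^{-1}}\Psi_R,\Psi_R}\leq C$.

  With $\sigma=r-|w|$, split $J(r+L)$ by the functions $b(a^{-1}x_\sigma)$,
  and split $J(r)$ by the functions $b(ax_{\sigma+L})$. In the resulting
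  expression for $J(r)$, substitute $(ga,a^{-1}w)$ for $(g,w)$. Up to the two
  splitting errors, we obtain
  $$J(r)-J(r+L)=\sum_{w,a}
  \ip{(f^a-f)H_a^{r-|w|}\Psi^w,H_a^{r-|w|}\Psi^w}.$$
  This sum and the errors are bounded in terms of $L$ alone. The same is true
  for steps shorter than $L$, so $J\leq C_L$ on $[0,L]$.

  Integrate over $0\leq r\leq\ell R$ and divide by $R$. At a cost of
  $O_L(1/R)$, we may instead sum over $|w|\leq\ell R$ and integrate over a
  bounded interval of $\sigma$. The integrands are equicontinuous in $\sigma$,
  so the limit in $R$ passes under the integral. The errors disappear by
  \eqref{eq:split}. Let $E_a$ be the function which Claim \ref{cl:rigid}
  assigns to $(f_R^a-f_R)$, and put
  $P_\xi(a)=\iint(H_a^\sigma)^2dm_\xi\,d\sigma$. Then
  \begin{equation}\label{eq:tele}
    \int\sum_aP_\xi(a)E_a(\xi)\,dm_0(\xi)
    =\lim_R\frac1R\Bigl(\int_0^LJ-\int_{\ell R}^{\ell R+L}J\Bigr)
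    \leq\frac{QL}2.
  \end{equation}
  In the same way, \eqref{eq:mass} gives $\int\sum_aP_\xi(a)\,dm_0=\ell$.

  It remains to estimate $P_\xi$. Rotate the horospherical coordinates so that
  $\xi$ is at infinity. The map $(\eta,\sigma)\mapsto x_\sigma(\xi,\eta)$ sends
  $dm_\xi\,d\sigma$ to a fixed multiple of $s^{Q/2}$ times the volume element.
  So $\sum_aP_\xi(a)$ is bounded above and below, independently of $\xi$ and
  $L$. Where $H_a^\sigma\neq0$, the point $x_{\sigma+L}$ is near $o$, so
  $x_\sigma$ has height $O(e^{-2L})$ and $|a|\leq L+O(1)$. Thus
  $P_\xi(a)=O(e^{-QL})$.

  The assignment $T\mapsto E_T$ is linear, positive and unital. We apply Claim
  \ref{cl:lyap}(iii) to a countable dense set of admissible measures, and
  conclude that for almost every $\xi$,
  $$\sum_aP_\xi(a)E_a(\xi)\geq\bigl((Q-\kappa)L-C\bigr)\sum_aP_\xi(a),$$
  with $C$ independent of $L$. Now \eqref{eq:tele} gives
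  $\ell((Q-\kappa)L-C)\leq QL/2$. Let $L\to\infty$, and then $\kappa\to Q/2$.
\end{proof}

\section{Embeddings coming from $KK$-equivalences}

\begin{prop}\label{prop:embed}
  Let $\Gamma$ and $\Lambda$ be countable ICC groups, such that $\Gamma$ has
  property (T) and $\Lambda$ is weakly amenable. Put $A=C^*_r\Gamma$ and
  $B=C^*_r\Lambda$. Suppose that $x\in KK(A,B)$ and $y\in KK(B,A)$ satisfy
  $x\tens_By=1_A$. Then $\Gamma$ is weakly amenable, and $L\Gamma$ embeds into
  $(L\Lambda)^t$ for some $t>0$.
\end{prop}

The proof starts with a rank count for a Kazhdan projection, in the spirit of
\cite{Sk,Sp}. We combine it with Connes' use of central vectors \cite{Con}.
A vector $\eta$ in an $A$--$A$ bimodule is \emph{central} if
$\lambda(\gamma)\eta=\eta\lambda(\gamma)$ for all $\gamma\in\Gamma$.

\begin{claim}\label{cl:central}
  If a Kasparov module $(E,\pi,F)$ represents $1_A$, then
  $E\tens_A\ell^2\Gamma$ has a nonzero central vector.
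\end{claim}

To reach the factor $L\Lambda$ we need an inequality which goes back to
Haagerup and Pisier (see \cite{Ha,Pi}). We include a proof.

\begin{claim}\label{cl:HP}
  Let $M$ be a von Neumann algebra with a finite faithful normal trace $\Tr$.
  Let $\Theta:M\to L\Gamma$ be completely bounded, and let
  $v_1,\dots,v_l\in L\Gamma$ be unitaries. Suppose that
  $\tau(\Theta(\cdot)v_j^*)=\Tr(\,\cdot\,\xi_j)$ with $\xi_j\in M$. Then for all
  $x_j\in M$,
  $$\Bigl|\sum_j\tau(\Theta(x_j)v_j^*)\Bigr|\leq\|\Theta\|_{cb}\sqrt{l\alpha},$$
  where $\alpha$ is the norm of $T\mapsto\sum_jx_jTx_j^*$ on $L^2(M)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:central}]
  Consider first any Kasparov $(A,A)$-module. The projection $P$ onto the
  central vectors is the image of the Kazhdan projection of $\Gamma$. So it is a
  norm limit of linear combinations of the operators
  $\pi(\lambda(\gamma))\tens\rho(\gamma)$. We show that $P(T\tens1)$ is a
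  compact Hilbert space operator whenever $T\in\mathcal K(E)$.

  Let $(\eta_i)$ be an orthonormal basis of the central vectors. The normal
  functionals $a\mapsto\ip{\eta_ia,\eta_j}$ on $L\Gamma$ are tracial, so they
  equal $\delta_{ij}\tau$. Hence the vectors $\eta_i\lambda(\gamma)$ are
  orthonormal. For $\xi\in E$, the operator $T_\xi:\psi\mapsto\xi\tens\psi$
  therefore satisfies
  $$\|T_\xi^*P\|_2^2
  =\sum_{i,\gamma}|\ip{\eta_i\lambda(\gamma)^*,\xi\tens\delta_1}|^2
  \leq\|\xi\tens\delta_1\|^2.$$
  The operators $T_\xi T_{\xi'}^*$ span a dense subspace of
  $\mathcal K(E)\tens1$, so the assertion follows.

  Now $[F\tens1,P]$ lies in the closed span of
  $\mathcal K(E)\tens\rho(\Gamma)$. Consequently $P(F\tens1)P$ is an odd
  operator on the central vectors, which is self-adjoint and has square $1$
  modulo compact operators. Its index is additive, is invariant under operator
  homotopy, and vanishes on degenerate modules. So the index depends only on
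  the class in $KK(A,A)$ \cite[Theorem 18.5.3]{Bl}. For $E=A$ the central
  vectors are the multiples of $\delta_1$, and the index is $1$.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:HP}]
  Put $C=\|\Theta\|_{cb}\sqrt l$. By the Cauchy--Schwarz inequality,
  $|\sum\Tr(y_j\xi_j)|\leq C$ whenever $\sum y_jy_j^*\leq1$ or
  $\sum y_j^*y_j\leq1$. Let $a=(\varepsilon+\sum\xi_j^*\xi_j)^{1/2}$ and
  $b=(\varepsilon+\sum\xi_j\xi_j^*)^{1/2}$. The choices $y_j=a^{-1}\xi_j^*$ and
  $y_j=\xi_j^*b^{-1}$ show that $\Tr a$ and $\Tr b$ are at most $C+o(1)$ as
  $\varepsilon\to0$. Next,
  $$\Bigl|\sum_j\Tr(x_j\xi_j)\Bigr|^2\leq
  \sum_j\|a^{1/4}x_jb^{1/4}\|_2^2\;\sum_j\|b^{-1/4}\xi_ja^{-1/4}\|_2^2.$$
  The first sum is at most $\alpha(\Tr a\Tr b)^{1/2}$. The second equals
  $\sum_j\ip{b^{-1/2}\xi_j,\xi_ja^{-1/2}}$, which is at most
  $(\Tr a\Tr b)^{1/2}$. Let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:embed}]
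  Represent $x$ and $y$ on modules $E$ and $E'$. By the stabilization theorem,
  we regard $E$ as a summand of $\ell^2\tens B$, with left action $\pi$. The
  Kasparov product is represented on $E\tens_BE'$. Claim \ref{cl:central}
  thus gives a central unit vector
  $$\eta\in E\tens_BE'\tens_A\ell^2\Gamma
  \subset\ell^2\tens(E'\tens_A\ell^2\Gamma).$$
  The map $V:\delta_\gamma\mapsto\eta\lambda(\gamma)$ is an isometry of right
  $L\Gamma$-modules, and $V^*\pi(a)V=a$ for $a\in A$. Let $P_k$ be the
  projection onto the first $k$ coordinates of $\ell^2$. We get completely
  positive contractions
  $$\phi_k=P_k\pi(\cdot)P_k:A\to M_k(B),\qquad
  \psi_k=V^*(\cdot)V:M_k(B)\to L\Gamma,$$
  and $\psi_k\phi_k(a)\to a$ strongly.

  Let $T_i$ be the entrywise actions on $M_k(L\Lambda)$ of finitely supported
  multipliers witnessing weak amenability, with $\|T_i\|_{cb}\leq C$. The maps
  $\psi_kT_i\phi_k$ have finite rank. So the functions
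  $$u_{k,i}(\gamma)
  =\tau\bigl(\psi_kT_i\phi_k(\lambda(\gamma))\lambda(\gamma)^*\bigr)$$
  are square summable. They have completely bounded multiplier norm at most $C$,
  and they approximate $1$ pointwise. Truncating them shows that $\Gamma$ is
  weakly amenable (compare \cite[Theorem 12.3.10]{BO}).

  Let $\mathscr M=\pi(1)(\mathscr B(\ell^2)\bar\tens L\Lambda)\pi(1)$. We claim
  that the conjugation action of $\Gamma$ on $L^2(\mathscr M)$ has a nonzero
  invariant vector. Let $S\ni1$ be a finite symmetric generating set. If there
  were no such vector, then by property (T) the average of this action over $S$
  would have norm $r<1$.

  Let $\gamma_1,\dots,\gamma_l$ be the $l=|S|^d$ words of length $d$ in $S$.
  Apply Claim \ref{cl:HP} with $\Theta=\psi_kT_i$, $v_j=\lambda(\gamma_j)$ and
  $x_j=\phi_k(v_j)$. The operator defining $\alpha$ is a compression of the sum
  of the conjugations by the $\pi(v_j)$, so $\alpha\leq r^dl$. Hence
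  $$\Bigl|\frac1l\sum_ju_{k,i}(\gamma_j)\Bigr|\leq Cr^{d/2}.$$
  Passing to the limit in $i$ and then in $k$ gives $1\leq Cr^{d/2}$, which is
  false for large $d$.

  Taking a spectral projection, we find a nonzero projection $e\in\mathscr M$ of
  finite trace which commutes with $\pi(A)$. So we have a unital
  *-homomorphism $A\to e\mathscr Me\cong(L\Lambda)^t$. It extends to an
  embedding of $L\Gamma$ if $A$ has a unique tracial state. By \cite{BKKO}, this
  is the case if $\Gamma$ has no nontrivial amenable normal subgroup.

  Let $\Gamma_0$ be an amenable normal subgroup. Since $\Gamma$ is weakly
  amenable, $\Gamma_0$ carries a mean which is invariant both under translations
  and under conjugation by $\Gamma$ \cite[Theorem A]{Oz}. If $\Gamma_0$ were
  infinite, the conjugation representation on $\ell^2(\Gamma\setminus\{1\})$
  would have almost invariant vectors. This is impossible for an ICC group with
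  property (T). So $\Gamma_0$ is finite, and hence trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  The lattice $\Gamma$ is weakly amenable. By Proposition \ref{prop:embed}, with
  the two groups interchanged, $\Lambda$ is weakly amenable and $L\Lambda$
  embeds into an amplification of $L\Gamma$. We may now apply the proposition
  as stated. Combining the two embeddings, we obtain unital inclusions
  $$L\Gamma\subset M_1\subset M_2,$$
  where $M_1$ is an amplification of $L\Lambda$ and $M_2$ is an amplification
  of $L\Gamma$.

  By Theorem \ref{thm:index} for the pair $(\Gamma,\Gamma)$, the space
  $L^2(M_2)$ contains a nonzero right $M_2$-submodule which is finitely
  generated as a left $L\Gamma$-module. Its closed span under $M_1$ is an
  $M_1$--$M_2$ bimodule. It is finitely generated on the left, and it has right
  dimension at most $1$. Undoing the amplifications and taking the conjugate
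  gives a nonzero bifinite $L\Gamma$--$L\Lambda$ bimodule.
\end{proof}

In either case of Corollary \ref{cor:comm} we now have a nonzero bifinite
bimodule, by Theorem \ref{thm:main} or by Theorem \ref{thm:index}. The
classification in \cite{OAI} then provides an isomorphism between subgroups of
finite index, and the corollary follows.

\end{document}
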